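\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\DeclareMathOperator{\STAB}{STAB}
\DeclareMathOperator{\QSTAB}{QSTAB}
\DeclareMathOperator{\xc}{xc}
\newcommand{\nnr}{\operatorname{rank}_+}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{Approximate extended formulations, perfect graphs,\\ and fractional containers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The stable set polytope of an $n$-vertex perfect graph has a semidefinite description of polynomial size. Yannakakis showed in 1991 that it also has a linear extended formulation of size $n^{O(\log n)}$, and whether polynomial size suffices has been open since. In this paper, we study the approximate version of this question. For every $\varepsilon\in(0,1/2]$ and every perfect graph, we construct a linear relaxation of size $n^{O(\log(1/\varepsilon))}$ with integrality gap at most $1+n^{\varepsilon}$. The best gap previously known at polynomial size was $O(\sqrt n)$. We also construct a relaxation of size $n^{O(\log\log n+\log(1/\varepsilon))}$ with integrality gap at most $1+\varepsilon$. Both come from one randomized communication protocol, which computes a shift of the slack matrix in expectation. The protocol rests on a container lemma for cliques in sparse graphs with no induced cycle of length five or nine. We do not resolve the question for exact formulations.
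\end{abstract}

\section{Introduction}

Many polytopes of combinatorial optimization have far too many facets to be handed to a linear programming solver, and yet are projections of polyhedra with few facets. A linear description of such a polyhedron is an \emph{extended formulation} of the polytope, and its \emph{size} is its number of inequalities. The least size of an extended formulation of a polytope $Q$ is its \emph{extension complexity} $\xc(Q)$.

A prominent polytope whose extension complexity is not understood is the stable set polytope $\STAB(G)$ of a perfect graph $G$ on $n$ vertices. One can optimize over it in polynomial time, because it is a projection of a slice of the cone of positive semidefinite matrices of order $n+1$~\cite{GLS}. Its facets are given by nonnegativity and clique inequalities~\cite{Chvatal}, but there can be exponentially many of these.

Yannakakis~\cite{Yannakakis} related this polytope to the following game. Alice holds a clique $K$, Bob holds a stable set $S$, and they must decide whether $K$ and $S$ meet. He gave a deterministic protocol with $O(\log^2 n)$ bits and deduced that $\xc(\STAB(G))\leqslant n^{O(\log n)}$. Whether a polynomial bound holds is a long-standing problem, see~\cite{HuLaurent,AprileFaenza}. Such bounds are known for comparability graphs~\cite{Yannakakis} and for perfect graphs with a decomposition tree of logarithmic depth~\cite{HuLaurent}, among other subclasses. The protocol itself works for all graphs, and in that generality it is optimal. Indeed, following the superlogarithmic bound of G\"o\"os~\cite{Goos}, Pabbaraju~\cite{Pabbaraju} showed that merely certifying $K\cap S=\varnothing$ can take $\Omega(\log^2 n)$ bits.

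When no small exact formulation is at hand, it is natural to ask for an approximate one. A polytope $Q$ is a \emph{relaxation with gap $\gamma$} if $\STAB(G)\subseteq Q\subseteq\gamma\STAB(G)$. Optimizing over $Q$ then gives the maximum weight of a stable set within a factor $\gamma$, for all nonnegative weights. Bazzi, Fiorini, Pokutta and Svensson~\cite{BFPS}, using a result of Feige and Jozeph~\cite{FeigeJozeph}, observed that every graph has a relaxation of linear size with gap $O(\sqrt n)$. To our knowledge, nothing better was known for perfect graphs at polynomial size, and no constant gap was known at size $n^{o(\log n)}$.

\paragraph{Our contribution}
We improve on both bounds. We list the results first, and then describe the method together with the plan of the paper. Let $G$ be a perfect graph on $n$ vertices, and let $0<\varepsilon\leqslant 1/2$.

\begin{itemize}
\item We show that $\STAB(G)$ has a relaxation with gap $1+n^{\varepsilon}$ and size $n^{O(\log(1/\varepsilon))}$. Thus, at polynomial size, the exponent $1/2$ in the gap can be replaced by any positive constant.
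\item We show that $\STAB(G)$ has a relaxation with gap $1+\varepsilon$ and size $n^{O(\log\log n+\log(1/\varepsilon))}$. In particular, size $n^{O(\log\log n)}$ is enough for gap $1+o(1)$.
\item We prove that the clique inequalities can be approximated with the same bounds in every graph that has no induced $C_5$, $C_9$ or $\overline{C_9}$. The strong perfect graph theorem is not used.
\end{itemize}

These results (Theorem~\ref{thm:main} and Corollary~\ref{cor:perfect}) fall short of answering Yannakakis' question. Our relaxations are not exact, and their size is polynomial only when the gap is a power of $n$.

In more detail, we bound the nonnegative rank of the matrix $\gamma-|K\cap S|$. Its logarithm is, up to rounding, the least cost of a randomized protocol computing the matrix in expectation, by a theorem of Faenza, Fiorini, Grappe and Tiwary~\cite{FFGT} and Zhang~\cite{Zhang}. Such protocols have been used to build approximate formulations for knapsack~\cite{BFHS}, and protocols for approximating Gomory closures are given in~\cite{EFRW}. Section~\ref{sec:protocols} gives two rules for composing protocols.

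The usual way to beat $\log^2 n$ bits on a class of graphs is to find two linear-size sets of vertices with all or no edges between them, so that a single bit discards one of the two~\cite{BLT}. Perfect graphs need not contain such sets~\cite{Fox}. In our protocol the players instead maintain weights on the vertices and update them multiplicatively, as in~\cite{AHK}. In each round, a sparse or dense set carrying a constant fraction of the weight is split into $O(\log\log n)$ layers. On the $j$-th layer, one player can use $O(2^j)$ bits to name a random set of relative weight $O(2^{-2^j})$, which contains each of her vertices in that layer with constant probability (Section~\ref{sec:containers}). She sends this message only with probability about $2^{-j}$. Each layer then costs $O(1)$ bits in expectation, while the rare large gains keep the weight of the vertex in $K\cap S$ from drifting down (Section~\ref{sec:main}).

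\section{Preliminary definitions and results}

Graphs are finite and simple, and $\lg$ is the logarithm in base $2$. In a graph $G=(V,E)$, we write $u\sim v$ if $uv\in E$. The set of neighbors of $v$ is $N(v)$, and $N[v]:=N(v)\cup\{v\}$. A set $R$ is \emph{dominating} if it meets $N[v]$ for every $v$. For $w\in\R^V$ and $U\subseteq V$, we let $w(U):=\sum_{v\in U}w(v)$. The bracket $[\,\cdot\,]$ is $1$ if the statement inside holds and $0$ otherwise.

\subsection{Relaxations and nonnegative rank}

The polytope $\STAB(G)$ is the convex hull of the characteristic vectors $\chi^S$ of the stable sets $S$ of $G$. It is contained in
\[
\QSTAB(G):=\{x\in\R_+^V : x(K)\leqslant 1\text{ for every clique }K\},
\]
and the two polytopes are equal when $G$ is perfect~\cite{Chvatal}.

The \emph{nonnegative rank} $\nnr(M)$ is the least number of nonnegative rank-one matrices that sum to $M$. It is subadditive, and it is submultiplicative under entrywise products. All our matrices have a row for each clique $K$ and a column for each stable set $S$. Note that $|K\cap S|\leqslant 1$. The next lemma is the easy half of the factorization theorem of~\cite{Yannakakis}, in the approximate form of~\cite{BraunFPS}.

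\begin{lemma}\label{lem:LP}
Let $G$ have $n$ vertices and let $\gamma\geqslant1$. If the matrix $\gamma-|K\cap S|$ has nonnegative rank at most $r$, then some polytope $Q$ satisfies $\STAB(G)\subseteq Q\subseteq\gamma\QSTAB(G)$ and $\xc(Q)\leqslant r+n$.
\end{lemma}

\begin{proof}
Write $\gamma-|K\cap S|=a_K^\top b_S$ with $a_K,b_S\in\R_+^r$. Let $Q$ be the set of $x\in\R_+^V$ for which some $u\in\R_+^r$ satisfies $x(K)+a_K^\top u=\gamma$ for all cliques $K$. Taking $u=b_S$ shows that $\chi^S\in Q$. Since $a_K^\top u\geqslant0$, every $x\in Q$ satisfies $x(K)\leqslant\gamma$.
\end{proof}

\subsection{Graphs relevant to this work}

Let $\mathcal G$ be the class of graphs with no induced $C_5$, $C_9$ or $\overline{C_9}$. These three graphs are imperfect, so $\mathcal G$ contains all perfect graphs. Since $C_5$ is self-complementary, $\mathcal G$ is closed under complementation. We need the following theorem.

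\begin{theorem}[R\"odl~\cite{Rodl}]\label{thm:rodl}
For every graph $H$ and every $\xi>0$ there is $\delta\in(0,1]$ with the following property. Every $N$-vertex graph with no induced $H$ has a set $X$ of at least $\delta N$ vertices that spans at most $\xi\binom{|X|}{2}$ edges or at most $\xi\binom{|X|}{2}$ non-edges.
\end{theorem}

We use it in a weighted form that controls the maximum degree.

\begin{lemma}\label{lem:sparse}
For every $\beta\in(0,1]$ there is $\sigma\in(0,1/16]$ with the following property. Let $G$ have no induced $C_5$, and let $w\in\R_+^V$ satisfy $w(v)<\sigma w(V)$ for all $v$. Then, after possibly replacing $G$ by its complement, there is a set $P\subseteq V$ such that $w(P)\geqslant8\sigma w(V)$ and $w(N[v]\cap P)\leqslant\beta w(P)$ for all $v\in P$.
\end{lemma}

\begin{proof}
Let $\xi:=\beta/4$, take $\delta$ from Theorem~\ref{thm:rodl} with $H=C_5$, and let $\sigma:=\beta\delta/16$. Delete the vertices of weight zero and scale so that $w(V)=1$. The hypothesis on $w$ is open, the conclusion is closed, and there are finitely many choices of $P$. So we may assume that $Nw$ is integral for some positive integer $N$.

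Replace each vertex $v$ by $Nw(v)$ pairwise nonadjacent copies. This creates no induced $C_5$, since no two vertices of $C_5$ have the same neighborhood. Take $X$ as in Theorem~\ref{thm:rodl}, and let $Nq(v)$ be the number of copies of $v$ in $X$. Then $q\leqslant w$ and $s:=q(V)\geqslant\delta$. After possibly complementing $G$, we have $\sum_{uv\in E}q(u)q(v)\leqslant\xi s^2/2$.

Choose $P\subseteq V$ to maximize
\[
f(P):=w(P)-\frac1{\xi s}\sum_{uv\in E,\ u,v\in P}w(u)w(v).
\]
For a random set that includes each $v$ independently with probability $q(v)/w(v)$, the expectation of $f$ is at least $s/2$. Hence $w(P)\geqslant s/2\geqslant\delta/2\geqslant8\sigma$. Removing a vertex $v$ from $P$ does not increase $f$, so $w(N(v)\cap P)\leqslant\xi s\leqslant\beta w(P)/2$. Finally, $w(v)<\sigma\leqslant\beta w(P)/2$.
\end{proof}

\section{Protocols with partial success}\label{sec:protocols}

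Fix a graph $G$ with $n$ vertices. For $y\in[0,1]^V$, define
\[
M_y(K,S):=1-y(K\cap S),\qquad \rho(y):=\nnr(M_y).
\]
One may think of $M_y$ as the expected output of a protocol that outputs $1$ unless it detects a common vertex, and that detects a common vertex $v$ with probability exactly $y(v)$. We have $\rho(\mathbf 0)=1$, and our aim is to bound $\rho(\gamma^{-1}\mathbf 1)$. Complementing $G$ transposes $M_y$ and so does not change $\rho(y)$.

Our first rule corresponds to testing a single vertex.

\begin{lemma}\label{lem:test}
If $y'$ is obtained from $y$ by setting one coordinate to zero, then $\rho(y)\leqslant2\rho(y')$.
\end{lemma}

\begin{proof}
Let $v$ be that coordinate. Since $|K\cap S|\leqslant1$, the matrix $M_y$ is the entrywise product of $M_{y'}$ and
\[
1-y(v)[v\in K][v\in S]=[v\notin K]+[v\in K]\bigl(1-y(v)[v\in S]\bigr),
\]
and the latter has nonnegative rank at most $2$.
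\end{proof}

The second rule corresponds to a random message of Alice. It only asks for a lower bound on the probability of detection, because the excess can be cancelled exactly at an additive cost.

\begin{lemma}\label{lem:mix}
Let $y,y^1,\dots,y^k\in[0,1]^V$. Suppose that for every clique $K$ there is a probability distribution $\pi_K$ on $\{1,\dots,k\}$ such that $\sum_i\pi_K(i)y^i(v)\geqslant y(v)$ for all $v\in K$. Then
\[
\rho(y)\leqslant n+1+\sum_{i\,:\,y^i\neq\mathbf 0}\rho(y^i).
\]
\end{lemma}

\begin{proof}
We have
\[
M_y(K,S)=\sum_i\pi_K(i)M_{y^i}(K,S)+\sum_{v\in V}[v\in K]\Bigl(\sum_i\pi_K(i)y^i(v)-y(v)\Bigr)[v\in S].
\]
The $i$-th term of the first sum is a nonnegative row scaling of $M_{y^i}$. The terms with $y^i=\mathbf 0$ add up to a nonnegative function of $K$ alone. Each of the $n$ terms of the second sum is a nonnegative function of $K$ times a nonnegative function of $S$.
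\end{proof}

\section{When small degrees force small containers}\label{sec:containers}

A nonempty family $\W$ of vertex sets is a family of \emph{fractional containers} for a graph if, for every clique $K$, there is a random $W\in\W$ such that $\Pr[v\in W]\geqslant1/10$ for all $v\in K$. In a sparse graph, the sets $N[v]$ form such a family and are small, but naming one of them takes $\lg n$ bits. We need a family whose cardinality does not depend on $n$.

\subsection{Graphs with a small dominating stable set}

\begin{lemma}\label{lem:containers}
Let $G$ have no induced $C_5$ or $C_9$, and let $0<\eta\leqslant1/8$. Let $\mu\in\R_+^V$ satisfy $\mu(V)\leqslant1$ and $\mu(N[v])\leqslant\eta^3$ for all $v$. If $G$ has a dominating stable set $R$ with $|R|\leqslant\eta^{-6}$, then it has a family $\W$ of fractional containers such that $|\W|\leqslant\eta^{-20}$ and $\mu(W)\leqslant6\eta$ for all $W\in\W$.
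\end{lemma}

\begin{proof}
If $V=\varnothing$, take $\W=\{\varnothing\}$. Otherwise, choose $h(v)\in R\cap N[v]$ for each vertex $v$. The \emph{cells} $A_x:=h^{-1}(x)$, for $x\in R$, partition $V$. We have $x\in A_x$ because $R$ is stable. We construct containers of three kinds.

\medskip\noindent\emph{Containers of the first kind.} For $x\in R$, let
\[
H_x:=N[x]\cup\{v:\mu(N(v)\cap A_x)>\eta^2\mu(A_x)\}.
\]
Double counting gives
\[
\sum_{v\in V}\mu(v)\,\mu(N(v)\cap A_x)=\sum_{u\in A_x}\mu(u)\,\mu(N(u))\leqslant\eta^3\mu(A_x).
\]
So the second set in the definition of $H_x$ has weight at most $\eta$ (it is empty if $\mu(A_x)=0$), and $\mu(H_x)\leqslant2\eta$.

\medskip\noindent\emph{Scattered triangles.} Call an ordered triangle $T=(v_1,v_2,v_3)$ \emph{scattered} if $v_i\notin H_{h(v_j)}$ for all $i\neq j$. Its \emph{type} is $\tau=(x_1,x_2,x_3)$, where $x_i:=h(v_i)$. For $i\neq j$ we have $v_j\in N[x_j]$ and $v_i\notin N[x_j]$. It follows that $x_1,x_2,x_3$ are distinct, that $v_j\neq x_j$, and that $v_i\sim x_j$ exactly when $i=j$.

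Two scattered triangles $T=(v_1,v_2,v_3)$ and $T'=(v_1',v_2',v_3')$ of the same type are \emph{apart} if $v_i\not\sim v_j'$ for all $i\neq j$. They are then vertex-disjoint: vertices with different indices lie in different cells, and $v_i=v_i'$ would give $v_i\sim v_j'$. Moreover, we cannot have both $v_i\sim v_i'$ and $v_j\not\sim v_j'$, since then
\[
v_i,\ v_j,\ x_j,\ v_j',\ v_i'
\]
would be an induced $C_5$. So there are two cases. Either $v_i\sim v_i'$ for all $i$, and we say that $T$ and $T'$ form a \emph{prism}, or there is no edge between them, and we call them \emph{anticomplete}.

No three scattered triangles $T,T',T''$ of the same type are pairwise anticomplete, since then
\[
x_1,\ v_1,\ v_2,\ x_2,\ v_2',\ v_3',\ x_3,\ v_3'',\ v_1''
\]
would be an induced $C_9$. For each type $\tau$ that occurs, fix a maximal family $\mathcal F_\tau$ of pairwise anticomplete scattered triangles of type $\tau$. Thus $|\mathcal F_\tau|\leqslant2$.

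\medskip\noindent\emph{Containers of the second kind.} Fix $F=(r_1,r_2,r_3)\in\mathcal F_\tau$, and let $N[F]:=N[r_1]\cup N[r_2]\cup N[r_3]$. Let $\mathcal P_F$ be the set of scattered triangles of type $\tau$ that form a prism with $F$. For $T,T'\in\mathcal P_F$ (possibly equal), $i\neq j$ and $u\in V$, we have
\begin{equation}\label{eq:closure}
u\notin N[r_i]\cup N[r_j],\quad u\sim v_i,\quad u\sim v_j'\qquad\Longrightarrow\qquad v_i\sim v_j',
\end{equation}
since otherwise $u,v_i,r_i,r_j,v_j'$ is an induced $C_5$.

Write $T\approx_{ij}T'$ if $v_i\sim v_j'$. For $\{i,j,k\}=\{1,2,3\}$ and $T''\in\mathcal P_F$, applying~\eqref{eq:closure} with $u=v_k''$ gives
\begin{equation}\label{eq:trans}
T\approx_{ik}T''\ \text{ and }\ T''\approx_{kj}T'\qquad\Longrightarrow\qquad T\approx_{ij}T'.
\end{equation}
All six relations are reflexive. Taking $T''=T$ or $T''=T'$ in~\eqref{eq:trans}, we see that each of $\approx_{kj}$ and $\approx_{ik}$ implies $\approx_{ij}$. Going around the cycle $12,13,23,21,31,32$ shows that the six relations coincide. The common relation $\approx$ is symmetric, because $T\approx_{12}T'$ means $T'\approx_{21}T$, and it is transitive by~\eqref{eq:trans}. So it is an equivalence relation on $\mathcal P_F$.

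For an equivalence class $\mathcal E$, let $D(\mathcal E)$ be the set of vertices outside $N[F]$ that are adjacent to all three vertices of some triangle in $\mathcal E$. By~\eqref{eq:closure}, the sets $D(\mathcal E)$ are pairwise disjoint. Call $\mathcal E$ \emph{large} if $\mu(D(\mathcal E))>\eta$, and \emph{small} otherwise. There are at most $1/\eta$ large classes.

Put the sets $D(\mathcal E)$ of the small classes into bins one at a time, closing a bin as soon as its weight exceeds $\eta$. This gives at most $1/\eta+1$ bins, each of weight at most $2\eta$. The union of $N[F]$ with the sets in one bin is a container of the second kind. Its weight is at most $3\eta^3+2\eta\leqslant3\eta$.

\medskip\noindent\emph{Containers of the third kind.} For each type $\tau$, let the \emph{reference triangles} be the members of $\mathcal F_\tau$, together with one triangle from each large class of $\mathcal P_F$ for each $F\in\mathcal F_\tau$. There are at most $2+2/\eta\leqslant3/\eta$ of them. For $i\in\{1,2,3\}$, let $B_{\tau,i}$ be the set of vertices of $A_{x_i}$ that are adjacent, for some $j\neq i$, to the $j$-th vertex of a reference triangle of type $\tau$. Reference triangles are scattered, so
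\[
\mu(B_{\tau,i})\leqslant 2\cdot\frac3\eta\cdot\eta^2\mu(A_{x_i})=6\eta\,\mu(A_{x_i}).
\]
For $x,x'\in R$, let $B_i(x,x')$ be the union of the sets $B_{\tau,i}$ over the types $\tau$ that become $(x,x')$ when their $i$-th entry is deleted. These are the containers of the third kind. The types in the union have distinct $i$-th entries, so $\mu(B_i(x,x'))\leqslant6\eta$.

\medskip\noindent\emph{The covering property.} Let $\W$ consist of all the containers above. With $m:=|R|$, we have
\[
|\W|\leqslant m+2m^3(1/\eta+1)+3m^2\leqslant 8m^3/\eta\leqslant\eta^{-20}.
\]
Let $K$ be a nonempty clique. By the minimax theorem, it suffices to show that for every probability distribution $\lambda$ on $K$, some $W\in\W$ has $\lambda(W\cap K)\geqslant1/10$. Suppose this fails for $\lambda$, and draw $v_1,v_2,v_3$ independently from $\lambda$. Consider the six events $v_i\in H_{h(v_j)}$ with $i\neq j$, and the three events $v_i\in B_i(h(v_j),h(v_k))$ with $\{i,j,k\}=\{1,2,3\}$ and $j<k$. In each of them the container is independent of $v_i$, so each has probability less than $1/10$. Fix an outcome $T=(v_1,v_2,v_3)$ in which none of the nine events occurs.

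The three vertices are distinct because $v_j\in H_{h(v_j)}$. So $T$ is a scattered triangle in $K$, of type $\tau$ say. Since $v_i\notin B_{\tau,i}$ for all $i$, it is apart from every reference triangle of type $\tau$. By the maximality of $\mathcal F_\tau$, it forms a prism with some $F\in\mathcal F_\tau$. Its class $\mathcal E$ in $\mathcal P_F$ is small, because a large class contains a reference triangle and equivalent triangles are not apart.

Now $v_1,v_2,v_3\in N[F]$, and every other vertex of $K$ is adjacent to all three of them. Hence $K\subseteq N[F]\cup D(\mathcal E)$. So a container of the second kind includes all of $K$, contrary to the choice of $\lambda$.
\end{proof}

\subsection{Arbitrary weights}

Degrees in a sparse graph can lie on many different scales. We separate these scales by repeatedly removing a closed neighborhood of maximum weight. Greedy choices of this kind are familiar from the graph container method~\cite{KleitmanWinston} and from the Erd\H{o}s--Hajnal theorem for $C_5$~\cite{CSSS}.

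For the rest of the paper, $n\geqslant2$ and
\[
J:=\max\{10,\lceil\lg\lg n\rceil\},\qquad t_j:=2^j,\qquad \eta_j:=2^{-t_j}.
\]
Sums over $j$ run from $10$ to $J$. We let $\sigma$ be the absolute constant given by Lemma~\ref{lem:sparse} for $\beta=\eta_{10}^3$.

\begin{lemma}\label{lem:layers}
Let $G\in\mathcal G$ have $n$ vertices, and let $w\in\R_+^V$ satisfy $w(v)<\sigma w(V)$ for all $v$. After possibly complementing $G$, there are disjoint sets $P_{10},\dots,P_J\subseteq V$ whose union $P$ satisfies $w(P)\geqslant8\sigma w(V)$, and such that each $G[P_j]$ has a family $\W_j$ of fractional containers with
\[
|\W_j|\leqslant2^{20t_j}\qquad\text{and}\qquad w(W)\leqslant6\cdot2^{-t_j}w(P)\quad\text{for all }W\in\W_j.
\]
\end{lemma}

\begin{proof}
Take $P$ from Lemma~\ref{lem:sparse}, and let $\mu:=w/w(P)$ on $P$. Set $V_1:=P$. While $V_i\neq\varnothing$, choose $x_i\in V_i$ to maximize $d_i:=\mu(N[x_i]\cap V_i)$, and set $V_{i+1}:=V_i\setminus N[x_i]$. The vertices $x_i$ form a stable set, the sets $N[x_i]\cap V_i$ partition $P$, and $d_i\leqslant\eta_{10}^3$ for all $i$.

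Assign the index $i$ to the largest $j\in\{10,\dots,J\}$ with $d_i\leqslant\eta_j^3$. Let $P_j$ be the union of the sets $N[x_i]\cap V_i$, and $R_j$ the set of the vertices $x_i$, over the indices $i$ assigned to $j$. Then $R_j$ is a dominating stable set of $G[P_j]$.

If $j<J$, every index assigned to $j$ has $d_i>\eta_{j+1}^3=\eta_j^6$, so $|R_j|\leqslant\eta_j^{-6}$. For $j=J$, we have $|R_J|\leqslant n\leqslant\eta_J^{-1}$. If $i$ is the first index assigned to $j$, then $P_j\subseteq V_i$, and so $\mu(N[v]\cap P_j)\leqslant d_i\leqslant\eta_j^3$ for all $v\in P_j$. Hence Lemma~\ref{lem:containers} applies to $G[P_j]$ with $\eta=\eta_j$.
\end{proof}

\section{The stable set polytope of a perfect graph}\label{sec:main}

\subsection{The protocol}

Fix a real number $\theta$ with $0<|\theta|\leqslant1$. We are heading for the gap $1+n^\theta$, and both signs of $\theta$ will be used. For $x>0$, let
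\[
\phi(x):=\frac{x^\theta-1}{\theta}=\int_0^{\ln x}e^{\theta u}\,du.
\]
The function $\phi$ is increasing, $\phi(1)=0$, and
\begin{equation}\label{eq:product}
\phi(xx')=\phi(x)+x^\theta\phi(x').
\end{equation}
The integral representation shows that
\begin{equation}\label{eq:log}
|\phi(x)|\leqslant2|\ln x|\ \text{ if }x^\theta\leqslant2,\qquad\qquad |\phi(x)|\geqslant\tfrac12|\ln x|\ \text{ if }x^\theta\geqslant\tfrac12.
\end{equation}
A container from the $j$-th layer will be sent with probability $p_j$, and the expected number of bits in a round will be $O(1+\Lambda)$, where
\[
p_j:=\frac{30}{\phi(2^{t_j/4})},\qquad\Lambda:=\sum_jp_jt_j.
\]

\begin{proposition}\label{prop:protocol}
Let $G\in\mathcal G$ have $n$ vertices, suppose that $\sum_jp_j\leqslant1$, and let $c:=200(1+\Lambda)/\sigma$. Then the matrix $1+n^\theta-|K\cap S|$ has nonnegative rank at most $2(n+1)n^{2c}$.
\end{proposition}

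\begin{proof}
A state of the protocol is a vector $w\in\R_+^V$ with $w(V)\leqslant n^2$. To such a vector we associate $y^w\in[0,1]^V$, defined by
\[
y^w(v):=\frac{\phi(\max\{1,w(v)\})}{\phi(n^2)}.
\]
If $w(V)<1$, then $y^w=\mathbf 0$. We claim that
\begin{equation}\label{eq:claim}
\rho(y^w)\leqslant2(n+1)\,w(V)^c\qquad\text{whenever }1\leqslant w(V)\leqslant n^2.
\end{equation}
The proposition follows by taking $w=n\mathbf 1$, since then $y^w(v)=(n^\theta-1)/(n^{2\theta}-1)=1/(1+n^\theta)$ for all $v$.

We prove~\eqref{eq:claim} by induction on the least integer $k$ such that $(1-\sigma)^kw(V)<1$. So we may use~\eqref{eq:claim} for every $w'$ with $1\leqslant w'(V)\leqslant(1-\sigma)w(V)$. Note that $(1-\sigma)^c\leqslant1/4$.

\medskip\noindent\emph{Case 1: some vertex $v$ has $w(v)\geqslant\sigma w(V)$.} Obtain $w'$ from $w$ by setting the weight of $v$ to zero. Lemma~\ref{lem:test} gives $\rho(y^w)\leqslant2\rho(y^{w'})$. This is $2$ if $w'(V)<1$, and at most $4(n+1)(1-\sigma)^cw(V)^c$ otherwise. Either way, \eqref{eq:claim} holds.

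\medskip\noindent\emph{Case 2: there is no such vertex.} Apply Lemma~\ref{lem:layers}. Since $\rho$ is the same for $G$ and its complement, we may assume that no complementation is needed. (Otherwise it is Bob who speaks in this round.) Define
\[
\bar w(v):=\begin{cases}(1+\sigma)\,w(v)/2&\text{if }v\in P,\\ (1+\sigma)\,w(v)&\text{if }v\notin P.\end{cases}
\]
Let $\kappa_j:=2^{-21t_j/c}$. For each $j$ and each $W\in\W_j$, define
\[
w^{j,W}(v):=\begin{cases}\kappa_j\,2^{t_j/2}\,\bar w(v)&\text{if }v\in W,\\ \kappa_j\,\bar w(v)&\text{if }v\notin W.\end{cases}
\]
We call $\bar w$ and the vectors $w^{j,W}$ the \emph{successors} of $w$.

First, we bound their total weights. For $W\in\W_j$ we have $2^{t_j/2}w(W)\leqslant6\cdot2^{-t_j/2}w(P)\leqslant w(P)/2$. So both $\bar w(V)$ and $w^{j,W}(V)/\kappa_j$ are at most
\[
(1+\sigma)\bigl(w(V)-w(P)/4\bigr)\leqslant(1+\sigma)(1-2\sigma)\,w(V)\leqslant(1-\sigma)\,w(V).
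\]
Summing over all successors $w'$, we get
\begin{equation}\label{eq:kraft}
\sum_{w'}w'(V)^c\leqslant(1-\sigma)^c\,w(V)^c\Bigl(1+\sum_j2^{20t_j}\,2^{-21t_j}\Bigr)\leqslant\tfrac12\,w(V)^c.
\end{equation}

Second, we describe how Alice, holding the clique $K$, picks a random successor $w'$. With probability $1-\sum_jp_j$ she passes, and $w'=\bar w$. With probability $p_j$ she selects layer $j$. She then draws $W\in\W_j$ so that each vertex of $K\cap P_j$ lies in $W$ with probability at least $1/10$, and sets $w'=w^{j,W}$. We show that
\begin{equation}\label{eq:drift}
\E\bigl[y^{w'}(v)\bigr]\geqslant y^w(v)\qquad\text{for all }v\in K.
\end{equation}
This is clear if $w(v)\leqslant1$. Otherwise, it is enough to prove $\E[\phi(w'(v))]\geqslant\phi(w(v))$. Let $Z:=w'(v)/\bar w(v)$. By~\eqref{eq:product} with $x=\bar w(v)$, the last inequality is equivalent to
\begin{equation}\label{eq:Z}
\E[\phi(Z)]\geqslant\phi\bigl(w(v)/\bar w(v)\bigr).
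\end{equation}

We have $\kappa_j^\theta\leqslant2$ for all $j$. This is obvious if $\theta>0$. If $\theta<0$, then $\phi<1/|\theta|$, so $p_j\geqslant30|\theta|$ and $21|\theta|t_j\leqslant p_jt_j\leqslant c$. By~\eqref{eq:log}, therefore,
\begin{equation}\label{eq:loss}
\sum_jp_j\,\phi(\kappa_j)\geqslant-\sum_jp_j\,\frac{42t_j}{c}=-\frac{42\Lambda}{c}\geqslant-\frac\sigma4.
\end{equation}

Suppose that $v\notin P$. Then $\E[\phi(Z)]$ equals the left-hand side of~\eqref{eq:loss}. By~\eqref{eq:log}, the right-hand side of~\eqref{eq:Z} is $\phi(1/(1+\sigma))\leqslant-\frac12\ln(1+\sigma)\leqslant-\sigma/4$. So~\eqref{eq:Z} holds.

Suppose now that $v\in P_i$. As before, $Z=1$ if Alice passes, and $Z\geqslant\kappa_j$ if she selects layer $j$. In addition, with probability at least $p_i/10$ she selects layer $i$ and $v\in W$. In that event $Z=\kappa_i2^{t_i/2}\geqslant2^{t_i/4}$, because $c\geqslant84$. Since all $\phi(\kappa_j)$ are negative, \eqref{eq:loss} and~\eqref{eq:log} give
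\[
\E[\phi(Z)]\geqslant\frac{p_i}{10}\,\phi(2^{t_i/4})-\frac\sigma4=3-\frac\sigma4\geqslant2\geqslant\phi(2)\geqslant\phi\Bigl(\frac2{1+\sigma}\Bigr).
\]
So~\eqref{eq:Z} holds again, and~\eqref{eq:drift} is proved.

By~\eqref{eq:drift}, Lemma~\ref{lem:mix} applies to $y^w$ and the vectors $y^{w'}$. Every successor with $y^{w'}\neq\mathbf 0$ has $w'(V)\geqslant1$. Hence the induction hypothesis and~\eqref{eq:kraft} yield
\[
\rho(y^w)\leqslant n+1+2(n+1)\cdot\tfrac12\,w(V)^c\leqslant2(n+1)\,w(V)^c.\qedhere
\]
\end{proof}

\subsection{Size vs.\ gap}

It remains to choose $\theta$. The constants hidden in the next two statements are absolute.

\begin{theorem}\label{thm:main}
Let $G$ be a graph on $n\geqslant2$ vertices with no induced $C_5$, $C_9$ or $\overline{C_9}$, and let $0<\varepsilon\leqslant1/2$. There are polytopes $Q_1$ and $Q_2$ such that
\begin{align*}
\STAB(G)&\subseteq Q_1\subseteq(1+n^\varepsilon)\QSTAB(G), & \xc(Q_1)&\leqslant n^{O(\lg(1/\varepsilon))},\\
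\STAB(G)&\subseteq Q_2\subseteq(1+\varepsilon)\QSTAB(G), & \xc(Q_2)&\leqslant n^{O(\lg\lg n+\lg(1/\varepsilon))}.
\end{align*}
\end{theorem}

\begin{proof}
Let $u_j:=\ln(2^{t_j/4})$, so that $u_j\geqslant t_j/6$.

For $Q_1$, take $\theta:=\varepsilon$. Then $\phi(2^{t_j/4})\geqslant u_j+\varepsilon u_j^2/2$, and hence
\[
p_j\leqslant\min\Bigl\{\frac{180}{t_j},\ \frac{2160}{\varepsilon t_j^2}\Bigr\}.
\]
The first bound gives $\sum_jp_j\leqslant360/1024$. Using the first bound when $t_j<1/\varepsilon$ and the second otherwise, we get $\Lambda\leqslant180\lg(1/\varepsilon)+4320$. Proposition~\ref{prop:protocol} and Lemma~\ref{lem:LP} now provide $Q_1$.

For $Q_2$, we may assume that $n$ exceeds a suitable absolute constant, since otherwise $Q_2=\STAB(G)$ will do. Take $\theta:=-a$, where $a:=\lg\lg n/\lg n$, so that $n^\theta=1/\lg n$. Then
\[
\phi(2^{t_j/4})=\frac{1-e^{-au_j}}{a}\geqslant\frac{u_j}{1+au_j},\qquad\text{and so}\qquad p_j\leqslant\frac{180}{t_j}+30a.
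\]
For large $n$, we have $t_J\leqslant2\lg n$ and $\sum_jp_j\leqslant360/1024+30aJ\leqslant1$. Moreover,
\[
\Lambda\leqslant180J+60at_J=O(\lg\lg n).
\]
Let $\zeta:=1/(1+\lg n)$, so that $1-\zeta=1/(1+n^\theta)$. By Proposition~\ref{prop:protocol}, the matrix $1-(1-\zeta)|K\cap S|$ has nonnegative rank $n^{O(\lg\lg n)}$. Its $k$-th entrywise power is $1-(1-\zeta^k)|K\cap S|$, which therefore has nonnegative rank $n^{O(k\lg\lg n)}$. For $k:=\lceil\lg(2/\varepsilon)/\lg\lg n\rceil$ we have $\zeta^k\leqslant\varepsilon/2$, and so $\gamma:=1/(1-\zeta^k)\leqslant1+\varepsilon$. Lemma~\ref{lem:LP} with this $\gamma$ provides $Q_2$.
\end{proof}

Perfect graphs belong to $\mathcal G$ and satisfy $\QSTAB(G)=\STAB(G)$, which gives the bounds announced in the introduction.

\begin{cor}\label{cor:perfect}
Let $G$ be a perfect graph on $n\geqslant2$ vertices, and let $0<\varepsilon\leqslant1/2$. Then $\STAB(G)$ has a relaxation with gap $1+n^\varepsilon$ and extension complexity $n^{O(\lg(1/\varepsilon))}$, and a relaxation with gap $1+\varepsilon$ and extension complexity $n^{O(\lg\lg n+\lg(1/\varepsilon))}$.
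\end{cor}

\section{Concluding remarks}

The proof of Theorem~\ref{thm:main} shows that adding $(\lg n)^{-O(1)}$ to every entry of the clique slack matrix of a perfect graph brings its nonnegative rank down to $n^{O(\log\log n)}$. So no lower bound argument that tolerates such a shift can show that Yannakakis' formulation is optimal for perfect graphs.

We made no attempt to optimize the constants, which are very large, and we did not consider the time needed to write the formulations down.

The factor $\log\log n$ in the exponent comes from the number of layers in Lemma~\ref{lem:layers}. When $\theta$ is close to zero, each layer adds a constant to $\Lambda$, however little weight it carries. We do not know how to share this cost among the layers. It thus remains open whether perfect graphs admit relaxations of polynomial size with constant gap, and a fortiori whether they admit exact extended formulations of polynomial size.

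\end{document}
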